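\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Lie}{\mathcal L}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\W}{\mathcal W}
\newcommand{\Res}{\mathcal R}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tg}{\mathrm{tan}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]

\title[Closed vortex helices in the 3D Euler equations]{Closed vortex helices with compactly supported velocity in the 3D Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study steady solutions of the incompressible Euler equations in the whole space $\R^3$. We construct $C^\infty$ solutions whose velocity and pressure are supported in a thin solid torus around a closed helical curve, and which admit no continuous symmetry. To our knowledge, these are the first smooth compactly supported steady flows that are not assembled from axisymmetric ones. They are obtained by bending a straight vortex tube at the threshold of a helical kink, while keeping the same Diophantine rotation number on all its invariant tori.
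\end{abstract}
\maketitle

\section{Introduction}
A steady flow of an ideal incompressible fluid in $\R^3$ consists of a velocity $u$ and a pressure $p$ satisfying
\begin{equation}\label{euler}
(u\cdot\nabla)u+\nabla p=0,\qquad \dv u=0 .
\end{equation}
In terms of the Bernoulli function $H=p+\frac12|u|^2$, the first equation reads $u\times\curl u=\nabla H$. Streamlines and vortex lines therefore lie on the level sets of $H$.

We are concerned with flows organised around a thin tube, a subject going back to Helmholtz and Kelvin; see \cite{JS} for the related vortex filament conjecture. Constructions of concentrated tubes of permanent shape usually rely on a continuous symmetry, which reduces the problem to an elliptic equation in the plane. This is how vortex rings \cite{Fr}, vortex helices \cite{DDMW} and clusters of helices \cite{GM} were found. Averkiou and Musso \cite{AM}, and Averkiou, Musso and Yu \cite{AMY}, showed that the vorticity of such helices can be confined to thin tubes. These tubes are infinitely long, and the velocity is not localised. One is led to ask whether the entire motion can be confined to a closed tube, and whether symmetry is needed for this.

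Compact support is a severe restriction. It is impossible for Beltrami fields \cite{Na} and for axisymmetric flows without swirl \cite{JX}. The first smooth example was found by Gavrilov \cite{Ga} and revisited in \cite{CLV}. It is axisymmetric, and it comes from cutting off a special solution with $u\cdot\nabla p=0$; helical equilibria with this property appear in \cite{Sc}. Piecewise smooth flows with localised support are known in the axisymmetric class \cite{DEP} and in the helical class \cite{PW}, and nonradial $C^k$ examples are known in the plane \cite{EFR}. Without symmetry there is a further obstacle, pointed out by Grad \cite{Gr}: the equations are resonant on every level set of $H$ with rational rotation number. Non-symmetric solutions in bounded toroidal domains have been obtained with closed streamlines \cite{Lo} and with piecewise constant $H$ \cite{BL,ELP}. As far as we know, it has remained open whether a smooth compactly supported solution of \eqref{euler} must be a disjoint union of axisymmetric ones.

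\subsection{Statement of the main result}
We answer this question in the negative. For an integer $N$ and $\ve,\zeta>0$, consider the closed helix with $N$ turns
\begin{equation}\label{helix}
t\mapsto\big((1+\ve\zeta\cos Nt)\cos t,\ (1+\ve\zeta\cos Nt)\sin t,\ \ve\zeta\sin Nt\big).
\end{equation}

\begin{theorem}\label{main}
There exist a Diophantine number $\iota>1$ and constants $\zeta_0,C>0$ such that, for every $\zeta\in(0,\zeta_0)$ and every integer $N\ge C\zeta^{-2}$, problem \eqref{euler} has a solution $u,p\in C_c^\infty(\R^3)$ with the following properties, for some $\ve\in[(CN)^{-1},CN^{-1}]$.
\begin{enumerate}
\item[(i)] The support of $u$ is a smooth solid torus lying within distance $2\ve$ of the unit circle, and $u$ has no zeros in its interior.
\item[(ii)] The maximum set of $H$ is a closed streamline $\mathcal G$, with a parametrisation uniformly within $C\ve\zeta^{4/3}$ of \eqref{helix}. The rest of the interior is foliated by regular level sets of $H$. These are tori, on each of which $u$ is conjugate to a linear flow with rotation number $N\iota$.
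\item[(iii)] The flow is invariant under the rotation by $2\pi/N$ about the vertical axis. No nonzero Killing field of $\R^3$ commutes with $u$, even in a neighbourhood of $\mathcal G$.
\end{enumerate}
\end{theorem}

\begin{remark}
These flows do not satisfy $u\cdot\nabla p=0$. Otherwise $p$ would be constant on each torus, so $\nabla p$ would vanish on $\mathcal G$, and $\mathcal G$ would be straight. Read as magnetic fields, they are smooth magnetohydrostatic equilibria with nested flux surfaces and strictly monotone plasma pressure $-H$. Since the surrounding fluid is at rest, the total circulation around the tube is zero. Thus, unlike the filaments of \cite{AMY}, they are not driven by the binormal law. The tubes are unknotted, and we do not address their stability.
\end{remark}

\subsection{Reduction to a fixed solid torus}
Let $\T=\R/2\pi\mathbb Z$, $h>0$ and $\mu=(Nh)^{-1}$. On $\{x\in\R^2\times\T:x_1^2+x_2^2<4\}$ we use the metric
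\[G=dx_1^2+dx_2^2+h^2(1+\mu x_1)^2dx_3^2 .\]
The map
\begin{equation}\label{Pi}
\Pi(x)=\Big((1+\mu x_1)\cos\frac{x_3}N,\ (1+\mu x_1)\sin\frac{x_3}N,\ \mu x_2\Big)
\end{equation}
pulls the Euclidean metric back to $\mu^2G$. Hence a compactly supported steady flow for $G$, repeated $N$ times, gives a solution of \eqref{euler}. We regard $\mu$ as a small parameter and also allow $\mu=0$.

The reference domain is $M=\{(y,z)\in\R^2\times\T:|y|\le1\}$, with the volume $dy\,dz$. We write $(r,\theta)$ for the polar coordinates of $y$, set $\rho=1-r^2$, and call $r=0$ the \emph{axis} and $r=1$ the \emph{edge}. Given $\iota>1$ with $|l+\iota m|\ge c(|l|+|m|)^{-2}$ for all integers $(m,l)\neq(0,0)$, let
\[T=\partial_z+\iota\partial_\theta,\qquad b=a(r)T,\qquad A=a^2,\qquad \Lambda=-\frac{A'}{rA},\qquad q=\frac\iota h .\]
The \emph{profile} $a$ is smooth in $y$, positive for $r<1$ and zero at the edge.

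A dot denotes the Lie derivative $\Lie_T$, and $Z$ stands for either of $\Lie_{\partial_\theta},\Lie_{\partial_z}$. The average of a tensor $f$ over the shifts in $(\theta,z)$ is $\langle f\rangle$, and $f^\#=f-\langle f\rangle$. On tensors of zero average, $\Lie_T$ is invertible with a loss of at most four $Z$-derivatives. We write $\xi_r=dr(\xi)$ and $g(\xi)=g(\xi,\cdot)$, and the subscript $\tg$ selects the $(\theta,z)$ components. Even and odd refer to the reflection $(\theta,z)\mapsto(-\theta,-z)$, which in the target is an isometry of $G$.

Fix a nonzero smooth $\chi_0\ge0$ supported in $(\frac14,\frac12)$. In the same polar coordinates on the target, define
\[\varpi_1=\chi_0(r)\sin\theta\,dr,\qquad \varpi_2=\chi_0(r)\sin(z-\theta)\,dr,\qquad \varpi_\lambda=\lambda_1\varpi_1+\lambda_2\varpi_2 .\]
A \emph{state} is a triple $U=(X,\varphi,\lambda)$. Here $X:M\to\R^2\times\T$ is $C^1$ close to the inclusion $\Id$ and commutes with the reflection, $\varphi$ is an odd function, and $\lambda\in\R^2$. We set
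\[\psi=\rho\varphi,\qquad g=X^*G,\qquad \beta=g(T)+a^{-1}X^*\varpi_\lambda,\qquad \gamma=\langle\beta\rangle,\qquad \alpha=a\gamma .\]
The form $\beta$ is odd, so $\gamma$ has no $dr$ component. The \emph{projected problem} is
\begin{equation}\label{proj}
\Res(U)=(F,J)=0,\qquad F=\beta-\gamma-a^{-1}d(a\psi),\qquad J=(1+\mu X_1)\det DX-1 .
\end{equation}
If it holds, then $u=X_*b$ is divergence free and $X^*d(u^\flat+\varpi_\lambda)=d\alpha=dr\wedge\alpha'$. Contracting with $b$, we obtain
\begin{equation}\label{forced}
(\nabla_uu)^\flat+dp=-i_ud\varpi_\lambda,\qquad p=H-\tfrac12|u|^2,\qquad H=-\int_r^1a\,\alpha'(T)\,dr .
\end{equation}
Our task is thus to solve \eqref{proj} with $\lambda=0$ and a profile vanishing to infinite order at the edge. For $\mu=0$, the \emph{straight tube} $(\Id,0,0)$ solves \eqref{proj} for every profile. Its quantities carry the subscript $0$.

\begin{remark}
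Several ingredients are borrowed from plasma physics. The labels $(r,\theta,z)$ are Hamada coordinates \cite{Ha}, the bilinear form below is that of the energy principle \cite{BFKK}, and identity \eqref{newcomb} and the condition $\sigma>0$ are those of Newcomb and Suydam \cite{Ne}. Avoiding resonances through a constant irrotational winding was considered in the expansions of \cite{We}. The iteration follows Moser and Zehnder \cite{Ze}. The main point here is that Suydam's condition is compatible with a velocity that decays to zero and with a tube under no tension. It then provides an energy estimate that survives the loss of symmetry, both at the axis and at the edge.
\end{remark}

\subsection{Structure of the paper}
Section \ref{s2} computes the linearised operator. In Section \ref{s3} we choose a straight tube with no tension and one marginal helical mode. Section \ref{s4} contains the linear theory, part of whose proof is left to the Appendix. In Section \ref{s5} we solve \eqref{proj} for a profile vanishing to finite order, and in Section \ref{s6} we raise this order to infinity. Section \ref{s7} adjusts two parameters so that $\lambda=0$.

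\section{The linearised operator}\label{s2}
We write an increment of a state as $V=(DX\,\xi,\hat\varphi,\hat\lambda)$, with $\hat\psi=\rho\hat\varphi$. The vector field $\xi$ is even and need not be tangent to the edge. The variation of a pulled-back tensor is its Lie derivative along $\xi$, and $(\Lie_\xi g)(T)=\Lie_\xi(g(T))+g(\dot\xi)$. Hence
\begin{equation}\label{lin}
\begin{gathered}
D\Res(U)V=\Big(\Theta^\#-a^{-1}d(a\hat\psi),\ \dv\big((1+J)\xi\big)\Big),\\
\Theta=\Lie_\xi\beta+g(\dot\xi)+a^{-2}a'\xi_rX^*\varpi_\lambda+a^{-1}X^*\varpi_{\hat\lambda}.
\end{gathered}
\end{equation}
Let $\D_U$ be the operator obtained from \eqref{lin} by replacing $J$ by $0$, $\beta$ by $\beta-F$, and $g$ by
\[g-F\otimes dz-dz\otimes F+F(T)\,dz\otimes dz .\]
Then
\begin{equation}\label{approx}
\|D\Res(U)V-\D_UV\|_{C^0}\le C\|\Res(U)\|_{C^1}\|\xi\|_{C^1}.
\end{equation}
Whenever we discuss $\D_U$, the letters $g,\beta$ denote the modified tensors. They satisfy exactly
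\begin{equation}\label{exact}
\beta=g(T)+a^{-1}X^*\varpi_\lambda=\gamma+a^{-1}d(a\psi).
\end{equation}

\subsection{The weak form}
Since $[b,\xi]=a\dot\xi-a'\xi_rT$, formula \eqref{exact} gives
\begin{equation}\label{aTheta}
a\Theta=g([b,\xi])+i_\xi d\alpha+X^*\varpi_{\hat\lambda}+d\big(a\beta(\xi)\big).
\end{equation}
Let $\eta$ be even, divergence free and compactly supported in $\{r<1\}$. Then $\langle\eta\rangle=0$, and $[b,\eta]$ is divergence free with zero average. We pair \eqref{aTheta} with $[b,\eta]$, use $\alpha'=a'\gamma+a\gamma'$, and integrate the term $-a\dot\eta_r\alpha'(\xi)$ by parts along $T$. This yields
\begin{equation}\label{weak}
\int_Ma\Theta([b,\eta])=\B(\xi,\eta)+\sum_{i=1}^2\hat\lambda_iI_i^X(\eta),\qquad I_i^X(\eta)=\int_MX^*\varpi_i([b,\eta]),
\end{equation}
where
\begin{equation}\label{B}
\begin{gathered}
\B(\xi,\eta)=\int_MA\Big[g(\dot\xi,\dot\eta)+\xi_r\Xi(\dot\eta)+\eta_r\Xi(\dot\xi)+\frac{r\Lambda}2\Xi(T)\xi_r\eta_r\Big],\\
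\Xi=\gamma'+\frac{r\Lambda}2\omega,\qquad \omega=g(T)-\gamma=d\psi-\frac{r\Lambda}2\psi\,dr-a^{-1}X^*\varpi_\lambda .
\end{gathered}
\end{equation}
We write $I_i=I_i^{\Id}$, and let $\mathcal V$ be the completion of these test fields for the energy
\[E(\xi)=\int_MA\big(|\dot\xi|^2+r^2\Lambda\xi_r^2\big).\]

\subsection{The system near the edge}
Consider $\D_UV=(F^1,J^1)$ in the region $r\ge\frac23$, where the pulled-back forms $X^*\varpi_i$ vanish. There $\beta_\tg=\gamma+d_\tg\psi$, so $d\beta=dr\wedge\Upsilon$ for a smooth tangential form $\Upsilon$. Set $\Phi=\hat\psi-\beta(\xi)$. By Cartan's formula, the first equation splits into
\begin{align}
g(\dot\xi)_\tg&=d_\tg\Phi-\xi_r\Upsilon+F^1_\tg+c(r),\label{tang}\\
\partial_r\Phi+\frac{a'}a\hat\psi&=g(\dot\xi)_r-\Upsilon(\xi)-F^1_r,\label{rad}
\end{align}
where $c(r)$ is a shift-invariant tangential form. Equation \eqref{tang} can be solved for $\dot\xi_\tg$ by inverting the matrix $g_\tg$. The condition $\langle\dot\xi_\tg\rangle=0$ determines $c$, and $\Lie_T^{-1}$ then gives $\xi_\tg$. Evaluating \eqref{tang} on $T$, we also find
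\[\Lie_T\big(\beta(\xi)-\Phi\big)=\big[(\dot\beta_r-\Upsilon(T))\xi_r+F^1(T)+\rho\,d_\tg\dot\varphi(\xi)\big]^\# .\]
Consequently the linearised problem is equivalent, in this region, to
\begin{equation}\label{edge}
\begin{aligned}
\xi_\tg&=P_1(\Phi,\xi_r,F^1_\tg),\\
\partial_r(r\xi_r)&=r(J^1-\dv\xi_\tg),\\
A^{-1}\partial_r(A\Phi)&=\frac{a'}aP_2(\xi_r,F^1_\tg)-F^1_r+P_3(\Phi,\xi_r,F^1_\tg),\\
\hat\psi&=2\Phi-P_2(\xi_r,F^1_\tg)+\rho P_4(\Phi,\xi_r,F^1_\tg).
\end{aligned}
\end{equation}
The $P_i$ are linear \emph{tangential operators}. They are built from $Z$, $\Lie_T^{-1}$, averages, and multiplication by $g$, $\Upsilon$, $\dot\beta_r$, $d_\tg\dot\varphi$, $\rho a'/a$ and the inverses just used. In particular they contain no $r$-derivative of their arguments. Note that the singular coefficient $a'/a$ does not act on $\Phi$ on the right-hand side.

\section{Choice of the straight tube}\label{s3}
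For the straight tube, $\omega=0$ and $\gamma_0=\iota r^2d\theta+h^2dz$. Its \emph{tension} is, up to a positive factor,
\[\mathcal T_0=\int_0^1A\Big(1-\frac{q^2r^2}2\Big)r\,dr .\]
We begin with
\[A_0=(1+q_0^2r^2)^{-9/4}(1-r^2)^{600},\]
and choose $q_0$ so that $\mathcal T_0=0$ at $q=q_0$. This is possible because the integral is positive for small $q_0$, while for large $q_0$ it has the sign of $\int_0^\infty(1+t)^{-9/4}(1-\frac t2)\,dt=-\frac45$. We then set $A_s=A_0+sA_1$, with $A_1\in C_c^\infty(0,1)$ to be chosen.

A profile is called \emph{admissible} if it is the product of $\sqrt{A_s}$ and a nondecreasing function of $\rho$, smooth and positive for $\rho>0$, that equals $1$ for $\rho\ge\rho_0$. Even divergence-free fields decompose into modes $(m,l)\ne(0,0)$, with $\xi_r=f(r)\cos(m\theta+lz)$. These modes are orthogonal for $\B_0$ and $E$. The functionals $I_1$ and $I_2$ see only the modes $(1,0)$ and $(1,-1)$ respectively. Both are nonzero multiples of $\int\chi_0af\,r\,dr$, and for $I_2$ the multiple is positive.

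\begin{prop}\label{straight}
There exist $A_1$, a Diophantine $\iota>1$, constants $K,c,\rho_0>0$ and a rectangle $\mathcal P=\{|q-q_0|\le q_1,\ |s|\le s_1\}$ on which the following hold.
\begin{enumerate}
\item[(a)] For $A=A_s$, the tension $\mathcal T_0$ has the sign of $q_0-q$.
\item[(b)] For every admissible profile, $\Lambda(1+q^2r^2)-4q^2\ge c\Lambda\ge c^2$ and
\[|\B_0(\xi,\xi)|\le c^{-1}E(\xi),\qquad \B_0(\xi,\xi)+K\big(I_1(\xi)^2+I_2(\xi)^2\big)\ge cE(\xi).\]
\item[(c)] For $A=A_s$, the form $\B_0$ on the mode $(1,-1)$ is positive definite if $s=s_1$, and takes negative values if $s=-s_1$. Throughout $\mathcal P$, its minimiser under the constraint $I_2=1$ has $f(0)>0$.
\end{enumerate}
\end{prop}

\begin{proof}
Within this proof we stretch all lengths by $q$, so that the tube has radius $R=q$ and its streamlines have unit pitch. We put
\[\kappa=\frac l\iota,\qquad k=\kappa+m,\qquad \Sigma=m^2+\kappa^2r^2,\qquad \sigma=\Lambda(1+r^2)-4 .\]
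For $A_0$ and $q=q_0$, the function $\sigma=\frac12+1200(1+r^2)/(R^2-r^2)$ is increasing. For nearby parameters and all admissible profiles, $\sigma\ge\frac25$. This gives the first claim in (b).

\smallskip\noindent\textbf{Step 1: the form on a mode.}
Write $\xi=f\cos(m\theta+lz)e_r-(f_\theta e_\theta+f_ze_z)\sin(m\theta+lz)$. Up to a positive factor, $\B_0(\xi,\xi)$ equals
\begin{equation}\label{W}
\W=\int_0^RA\big[k^2(f^2+f_\theta^2+f_z^2)-4kff_\theta+r^2\Lambda f^2\big]r\,dr,
\end{equation}
and $E$ is comparable to the same integral without the cross term. Incompressibility reads $(rf)'=mf_\theta+\kappa rf_z$. With $v=\kappa f_\theta-mf_z/r$, we have
\[f_\theta^2+f_z^2=\frac{((rf)')^2+r^2v^2}\Sigma,\qquad f_\theta=\frac{m(rf)'+\kappa r^2v}\Sigma .\]
Completing squares, the bracket in \eqref{W} becomes
\[\frac{(krf'+(\kappa-m)f)^2+r^2(kv-2\kappa f)^2}{\Sigma}+(k^2-4+r^2\Lambda)f^2 .\]
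After integrating the product $ff'$ by parts, we arrive at
\begin{equation}\label{newcomb}
\begin{gathered}
\W=\int_0^R\frac{Ar}\Sigma\Big[k^2r^2f'^2+\Gamma f^2+r^2(kv-2\kappa f)^2\Big]dr,\\
\Gamma=\kappa^2r^2\sigma+k^2(\Sigma-1)+\frac{2\kappa^2r^2(\kappa^2-m^2)}\Sigma .
\end{gathered}
\end{equation}
If $m=0$, then $\Gamma/\Sigma=\sigma+\kappa^2+r^{-2}>0$. We also have $\Gamma>0$ if $m\ge2$. This is clear when $|\kappa|\ge m$. Otherwise set $w=\kappa^2r^2/m^2$. From $m^2-\kappa^2\le2mk$ and $4w\le(1+w)^2$ we get
\[\Gamma\ge m^2w\sigma+3k^2-\frac{4mkw}{1+w}\ge m^2w\sigma+3k^2-2mk\sqrt w>0,\]
because $\sigma>\frac13$. Since $(m,l)$ and $(-m,-l)$ are the same mode, only $m=1$ remains.

\smallskip\noindent\textbf{Step 2: the helical mode.}
Take $A=A_0$, $q=q_0$ and $m=1$, and regard $\kappa$ as a real parameter. Minimising over $v$ leaves
\[\W_\kappa(f)=\int_0^R\frac{Ar^3}\Sigma\big[k^2f'^2+\kappa^2\Gamma_1f^2\big]dr,\qquad \Gamma_1=\sigma+k^2-\frac{2(1-\kappa^2)}\Sigma .\]
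For $k\neq0$, let $\nu(\kappa)$ be its lowest eigenvalue relative to $\int Ar^3f^2$. It is simple, with a positive eigenfunction. As $A$ vanishes to high order at the edge, all functions of finite energy are allowed.

For $\kappa=0$ the form is nonnegative and vanishes only on constants. For $|\kappa|\ge1$, and for $\kappa$ near $-1$, we have $\Gamma_1>0$. On the other hand,
\[\int_0^RAr^3(\sigma-1)\,dr=2\int_0^RA\Big(1-\frac{r^2}2\Big)r\,dr=0,\]
so $\W_\kappa(1)=2\kappa^3\int Ar^3\,dr+O(\kappa^4)$, which is negative for small $\kappa<0$. Hence $\nu$ has a smallest zero $\kappa_*$ in $(-1,0)$. The form $\W_\kappa$ is strictly larger than $\W_{-\kappa}$ when $\kappa>0$. Therefore, with $\iota_*=-1/\kappa_*>1$, the form is positive definite on every mode $(1,l)$ with $l\ne0,-1$.

Let $f_*=1+f_2r^2+O(r^4)$ be the ground state at $\kappa=\kappa_*$. The function $\Gamma_1$ is increasing and must be negative somewhere, so $\Gamma_1(0)<0$. The differential equation for $f_*$ then gives $8k^2f_2=\kappa^2\Gamma_1(0)<0$.

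The form is linear in $A$. Integrating $A'$ by parts, we have $\W_\kappa(f_*)=\int A\,\Omega\,dr$ with
\[\Omega=\frac{k^2r^3f_*'^2}\Sigma+\frac{\kappa^2r^3}\Sigma\Big(k^2-4-\frac{2(1-\kappa^2)}\Sigma\Big)f_*^2+\Big(\frac{\kappa^2r^2(1+r^2)f_*^2}\Sigma\Big)' .\]
Near the axis,
\[\Omega=2\kappa^2r\Big(1-\frac{r^2}2\Big)+\kappa^2(8f_2+2\kappa-\kappa^2)r^3+O(r^5),\]
and $8f_2+2\kappa-\kappa^2<0$. Thus $\Omega$ is not a multiple of $r(1-r^2/2)$. We can therefore choose $A_1$ with $\int A_1r(1-r^2/2)\,dr=0$ and $\int A_1\Omega\,dr>0$. The first condition gives (a). The second gives $\partial_s\nu(\kappa_*)>0$ at $s=0$.

At $(\iota,q,s)=(\iota_*,q_0,0)$, the form on the mode $(1,-1)$ is positive definite on $\{I_2=0\}$, and the constrained minimiser is a positive multiple of $f_*$. Near the axis, the minimiser always solves the homogeneous equation. So the positivity on $\{I_2=0\}$ and the inequality $f(0)>0$ persist for nearby parameters, as does the positivity of the modes $(1,l)$ with $l\neq0,-1$. We first fix $s_1$ small, then a Diophantine $\iota$ close to $\iota_*$, and then $q_1$ small. This proves (c).

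\smallskip\noindent\textbf{Step 3: coercivity.}
If $|k|\ge4$, then \eqref{W} shows that $\W$ is comparable to $E$. If $|k|\le4$ and $|m|$ is large, then $\kappa^2/\Sigma$ is bounded above and below, and the last term of $\Gamma/\Sigma$ is $O(r^2/|m|)$. Thus $\Gamma/\Sigma$ is comparable to $k^2+r^2\Lambda$, and \eqref{newcomb} again shows that $\W$ is comparable to $E$. These bounds are uniform over admissible profiles.

Finitely many modes remain, and on each of them $k\neq0$. Hence $|\W|\le CE$. Hardy's inequality at the axis and the identity $\int A\Lambda r^3f^2=\int A(r^2f^2)'$ give, uniformly,
\[\W\ge cE-C\int_{\mathcal K}f^2\,dr\]
for a fixed compact interval $\mathcal K$ away from the axis and the edge. Moreover, the integrand in \eqref{newcomb} is nonnegative near the edge.

Suppose (b) failed along a sequence with $K\to\infty$ and $c,\rho_0\to0$. Fields of unit energy would then have a nonzero weak limit, of finite energy for some $A_s$, with $\W\le0$ and $I_1=I_2=0$. This contradicts Steps 1 and 2.
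\end{proof}

\section{Linear theory}\label{s4}
From now on $(q,s)\in\mathcal P$, and all estimates are uniform in these parameters. For a state $U$, let $\mathfrak c(U)$ denote the following collection:
\begin{itemize}
\item $\lambda$, and the derivatives of order at most $5$ of $X-\Id$ and $\varphi$, on $\{r\le\frac34\}$;
\item $X-\Id$, $Z^kD(X-\Id)$, $Z^k\partial_r\psi$ and $Z^k(\Lambda\psi)$ for $|k|\le2$, on $\{r\ge\frac12\}$.
\end{itemize}
We write $\|U\|_*$ for the largest of their supremum norms.

\begin{lemma}\label{coercive}
There is $\ve_0>0$, the same for all admissible profiles, such that if $\mu+\|U\|_*\le\ve_0$ and $|F|\le\ve_0$, then the form
\[\B_K=\B+K\big(I_1^X\otimes I_1^X+I_2^X\otimes I_2^X\big)\]
is bounded and coercive on $\mathcal V$, with uniform constants.
\end{lemma}

\begin{proof}
We show that each term of $\B-\B_0$ is bounded by $C\ve_0E$. This is clear for $g-g_0$, and likewise for the change in $I_i$.

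Since $\gamma$ is smooth and shift invariant, $\gamma'-\gamma_0'=c_1r\,d\theta+O(\ve_0r)$ for a constant $c_1=O(\ve_0)$. The remainder is controlled by $E$, and so is the contribution of $(\gamma'-\gamma_0')(T)=O(\ve_0r)$. The term in $c_1$ is a multiple of the cross term of $\B_0$. That cross term is bounded by $CE$, by Proposition \ref{straight}(b).

Finally, write $\omega=\omega_1+\omega_2\,dr$, where $\omega_2$ is the radial component multiplied by a radial cutoff that vanishes for $r\le\frac12$ and equals $1$ for $r\ge\frac34$. Then $\Lambda\omega_1=O(\ve_0)$ by \eqref{B}, so the terms containing $\omega_1$ are controlled by $E$. For $\omega_2$, integration along $T$ gives
\begin{equation}\label{parts}
\int_MAr\Lambda\,\omega_2(\xi_r\dot\eta_r+\eta_r\dot\xi_r)=-\int_MAr\Lambda\,\dot\omega_2\,\xi_r\eta_r ,
\end{equation}
and $\dot\omega_2=O(\ve_0)$. The lemma now follows from Proposition \ref{straight}(b).
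\end{proof}

Fix a smooth nondecreasing function $\tau$ with $\tau(t)=t$ near $0$ and $\tau(t)=1$ for $t\ge1$. An admissible profile $a_*$ has \emph{order $n$} if $a_*/\rho^n$ is smooth and positive up to the edge. In this section and the next, $n\ge300$ and
\begin{equation}\label{prof}
a=a_*\qquad\text{or}\qquad a=a_*\,\tau(\rho/\delta),\quad L^{-1}\le\delta\le\rho_0,
\end{equation}
where $L$ is a large parameter.

Each derivative across the tori will cost several derivatives along them, so we measure the two on different scales. For an exponent $\vartheta=\vartheta(n)\in(0,1)$ fixed in the Appendix, we write $f=O_L(\epsilon)$ if
\[|\nabla^jZ^kf|\le C_{jk}\,\epsilon\,L^{j+\vartheta|k|}\qquad\text{for all }j,k .\]
The constants may depend on $a_*$ and on the constants in the hypotheses, but never on $L$ or $\delta$.

\begin{prop}\label{linear}
Assume that $\mu+\|U\|_*\le\ve_0$, $\mathfrak c(U)=O_L(1)$ and $\Res(U)=O_L(L^{-10})$, with $L$ large. For data $(F^1,J^1)=O_L(1)$, with $F^1$ odd and of zero average and $J^1$ even, the problem
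\[\D_UV=(F^1,J^1)\]
has a solution $V=O_L(L^{10})$. It is linear in the data and continuous in $U$, $q$ and $s$. If $J^1=0$, it is characterised by $\xi\in\mathcal V$ and
\begin{equation}\label{LM}
\hat\lambda_i=KI_i^X(\xi),\qquad \B_K(\xi,\eta)=\int_MaF^1([b,\eta])\quad\text{for all }\eta\in\mathcal V .
\end{equation}
\end{prop}

The proof is given in the Appendix. It will matter that neither $\ve_0$ nor the exponent $10$ depends on $n$.

\section{Solvability of the projected problem}\label{s5}
\begin{prop}\label{newton}
Let $P\ge200$ and let $a$ be as in \eqref{prof} with $L=L_0$. Suppose that $U_0$ depends continuously on $(q,s)$ and satisfies
\[\mu+\|U_0\|_*\le\tfrac12\ve_0,\qquad \mathfrak c(U_0)=O_{L_0}(1),\qquad |\Res(U_0)|\le L_0^{-P}.\]
If $L_0$ is large enough, then \eqref{proj} has a solution $U$ that is smooth on $M$, depends continuously on $(q,s)$ in $C^\infty$, and satisfies
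\[\|U-U_0\|_{C^j}\le L_0^{-7P/10}\qquad\text{for }j\le P/10 .\]
\end{prop}

\begin{proof}
We use smoothing operators $S_L$ defined as follows. Extend across the edge by Seeley's reflection in $r$ \cite{Se}, mollify at scale $L^{-1}$, and then mollify along the shifts at scale $L^{-\vartheta}$. The kernels are radial Schwartz functions with vanishing higher moments. These operators preserve parity and are bounded on each $C^j$. They satisfy
\begin{equation}\label{smooth}
S_Lf=O_L(\|f\|_{C^0}),\qquad f=O_L(1)\ \Longrightarrow\ f-S_{L^{3/2}}f=O_L(L^{-p})\ \text{ for every }p .
\end{equation}
By the Landau--Kolmogorov inequalities, applied first to $\nabla$ and then to $Z$, the bounds $f=O_L(1)$ and $|f|\le\epsilon\le1$ imply $f=O_L(\epsilon^{9/10})$.

Set $L_{i+1}=L_i^{3/2}$ and $U_{i+1}=U_i+S_{L_{i+1}}V_i$, where $V_i$ is the solution of $\D_{U_i}V_i=-\Res(U_i)$ given by Proposition \ref{linear}. Let $\epsilon_i=\sup|\Res(U_i)|$. We prove by induction that
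\[\epsilon_i\le L_i^{-P},\qquad \mu+\|U_i\|_*\le\ve_0,\qquad \mathfrak c(U_i)=O_{L_i}(1),\]
with constants independent of $i$.

These bounds give $\Res(U_i)=O_{L_i}(1)$. Hence $\Res(U_i)=O_{L_i}(\epsilon_i^{9/10})$, and
\begin{equation}\label{Vi}
V_i=O_{L_i}\big(L_i^{10}\epsilon_i^{9/10}\big).
\end{equation}
In particular $|V_i|\le L_i^{-100}$ if $L_0$ is large. By the first property in \eqref{smooth}, the derivatives of order at most $6$ of $S_{L_{i+1}}V_i$ are $O_{L_{i+1}}(L_i^{-1})$, with constants that depend only on the smoothing operators. Summing over the previous steps gives the bounds on $\|U_{i+1}\|_*$ and $\mathfrak c(U_{i+1})$.

The map $\Res$ is of first order. Taylor's formula, \eqref{approx}, \eqref{smooth} and \eqref{Vi} therefore give, for every $p$,
\begin{equation}\label{rec}
\epsilon_{i+1}\le CL_i^{22}\epsilon_i^{9/5}+C_pL_i^{-p}.
\end{equation}
With $p=2P$, the right-hand side is at most $L_{i+1}^{-P}$, which closes the induction.

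Since $p$ is arbitrary, \eqref{rec} also shows that $\log(1/\epsilon_i)/\log L_i\to\infty$. By \eqref{Vi}, the sequence $U_i$ converges in $C^\infty$, uniformly on $\mathcal P$. For $j\le P/10$, the $C^j$ norms of the increments are at most $CL_i^{10-4P/5}$, and their sum satisfies the stated bound.
\end{proof}

We apply this to $a=\sqrt{A_s}$, which has order $300$. At the straight tube, solve \eqref{LM} with $F^1=a^{-1}\varpi_2$. The solution $\xi^*$ belongs to the mode $(1,-1)$ and satisfies $\B_K(\xi^*,\cdot)=I_2$. Subtracting $1$ from $\hat\lambda_2$ gives a smooth element $V^*$ of the kernel of the linearised operator, with
\[\lambda_1^*=0,\qquad \lambda_2^*=KI_2(\xi^*)-1,\qquad \B_0(\xi^*,\xi^*)=-\lambda_2^*I_2(\xi^*),\qquad I_2(\xi^*)>0 .\]
By Proposition \ref{straight}(c), $\lambda_2^*<0$ when $s=s_1$. When $s=-s_1$, there is $\eta$ in this mode with $\B_K(\eta,\eta)<KI_2(\eta)^2$. The Cauchy--Schwarz inequality gives $I_2(\eta)^2\le I_2(\xi^*)\B_K(\eta,\eta)$, so $\lambda_2^*>0$. Thus
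\begin{equation}\label{signs}
\pm\lambda_2^*<0\qquad\text{for }s=\pm s_1 .
\end{equation}
The field $\xi^*$ is a positive multiple of the constrained minimiser. After multiplying $V^*$ by a positive continuous function of $(q,s)$, we may assume that $\xi^*=(\cos z,\sin z,0)$ on the axis.

Now let $\mu=q/(\iota N)\le\zeta^2$. The state $(\Id,0,0)+\zeta V^*$ has residual at most $C\zeta^2$. For small $\zeta$, Proposition \ref{newton} with $P=200$ gives a smooth solution of \eqref{proj} satisfying
\begin{equation}\label{first}
U=(\Id,0,0)+\zeta V^*+O(\zeta^{7/5})\qquad\text{in }C^{20}.
\end{equation}

\section{Flattening the profile at the edge}\label{s6}
We next raise the order of the profile, one unit at a time, by changing it in very thin layers. Set
\[\mathfrak m(U)=\|\Lambda\psi\|_{C^{10}(\partial M)},\qquad j_n=\Big\lfloor\frac{n-2}{10}\Big\rfloor .\]

\begin{prop}\label{layer}
There is $C_*$, independent of $n$, with the following property. Let $U$ be a smooth solution of \eqref{proj}, continuous in $(q,s)$, for a profile $a$ of order $n\ge300$. Assume that
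\[\|X-\Id\|_{C^{20}(\partial M)}\le1,\qquad \mu+\|U\|_*+C_*n^{-2}\mathfrak m(U)\le\tfrac14\ve_0 .\]
Then for small $\delta$ there is a smooth solution $\tilde U$, continuous in $(q,s)$, for the profile $\tilde a=a\,\tau(\rho/\delta)$ of order $n+1$. As $\delta\to0$, it satisfies
\begin{gather}
\|\tilde U\|_*\le\|U\|_*+\frac{C_*}{n^2}\mathfrak m(U)+o(1),\qquad \mathfrak m(\tilde U)\le\Big(1+\frac{C_*}{n^2}\Big)\mathfrak m(U)+o(1),\label{size}\\
|\tilde\lambda-\lambda|+\|\tilde X-X\|_{C^{j_n}(\partial M)}+\sum_{j\le j_n}\sup_M\rho^j\big|\nabla^j(\tilde X-X,\tilde\psi-\psi)\big|=o(1).\label{close}
\end{gather}
\end{prop}

\begin{proof}
\textbf{Step 1: an approximate solution.}
On $\{r\ge\frac23\}$, we say that $f\in\mathcal S^j$ if, uniformly in $\delta$,
\[|\partial_r^iZ^kf|\le C_{ik}(\delta+\rho)^{j-i}\Big(\frac\delta{\delta+\rho}\Big)^n\qquad\text{for all }i,k .\]
A residual $(F,J)$ is of \emph{level $j$} if $F_\tg\in\mathcal S^{j+1}$ and $F_r,J\in\mathcal S^j$. For the new profile, $U$ has a residual of level $0$. Its only nonzero component is $F_r=-(\tilde a'/\tilde a-a'/a)\psi$.

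With $\tilde A=\tilde a^2$ regarded as a function of $\rho$, consider the averaging operator
\begin{equation}\label{hardy}
\mathcal Af(\rho)=\frac1{\tilde A(\rho)}\int_0^\rho\tilde Af\,\frac{d\rho'}{\rho'}=\int_0^1\frac{\tilde A(t\rho)}{\tilde A(\rho)}f(t\rho)\,\frac{dt}t .
\end{equation}
The quotient is $t^{2n}$ times a function whose $i$-th derivative in $\rho$ is $O((\delta+\rho)^{-i})$, uniformly in $t$. Hence $\mathcal A$ preserves $\mathcal S^j$ for $j\ge0$. Integration in $r$ from $r=\frac23$ maps $\mathcal S^j$ to $\mathcal S^{j+1}$ for $j\le n-2$.

We linearise the new problem at the fixed state $U$. The result is \eqref{edge}, with the old $g,\beta$ and with $\tilde a$ in place of $a$. Given data $(F^1,J^1)$ of level $j\le n-2$, define successively
\[\xi_r=\frac1r\int_{2/3}^rJ^1r\,dr,\qquad \tilde A^{-1}\partial_r(\tilde A\Phi)=\frac{\tilde a'}{\tilde a}P_2(\xi_r,F^1_\tg)-F^1_r ,\]
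integrating the second equation from the edge. Then define $\xi_\tg$ and $\hat\psi$ by \eqref{edge}. We obtain $\xi,\Phi\in\mathcal S^{j+1}$. The terms $\dv\xi_\tg$ and $P_3$ that were dropped form an error of level $j+1$. Equation \eqref{rad} holds up to this error, and it shows that $\hat\psi/\rho\in\mathcal S^j$.

The nonlinear terms also gain a level. Indeed, $F_\tg$ contains no radial derivative of $X$, while $F_r$ and $J$ are affine in $\partial_rX$. If $X$ has already been corrected by an element of $\mathcal S^1$, a further correction in $\mathcal S^{j+1}$ changes the nonlinear part of $F_\tg$ by an element of $\mathcal S^{j+2}$. It changes those of $F_r$ and $J$ by elements of $\mathcal S^{j+1}$.

We carry out the steps $j=0,\dots,n-2$, and cut off the total correction in $\frac34<r<\frac78$ at a cost $O(\delta^n)$. This gives a state $U_0$ with
\[|\Res(U_0)|\le C\delta^{n-1},\qquad \mathfrak c(U_0)=O_{1/\delta}(1),\]
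and $U_0$ satisfies \eqref{close}.

\smallskip\noindent\textbf{Step 2: the size of the correction.}
Elements of $\mathcal S^1$ are $O(\delta)$, and elements of $\mathcal S^0$ are $o(1)$ for $\rho\ge\sqrt\delta$. So in \eqref{size} only the step $j=0$ and the region $\rho\le\sqrt\delta$ matter. In that step $\xi_r=0$ and
\[\partial_\rho\Phi+\frac\Phi\ell=-\tau_1\varphi,\qquad \tau_1=\frac{t\tau'(t)}{\tau(t)}\Big|_{t=\rho/\delta},\qquad \ell=\frac{\tilde A}{\partial_\rho\tilde A}=\frac\rho{2(n+\tau_1+O(\rho))}.\]
An integration by parts gives
\[\partial_\rho\Phi=-\frac1{\ell\tilde A}\int_0^\rho\tilde A\,\partial_\rho(\ell\tau_1\varphi)\,d\rho' .\]
In this region $\int_0^\rho\tilde A\le C\ell\tilde A$ and $|\partial_\rho(\ell\tau_1)|\le C/n$, with $C$ independent of $n$. Also $\varphi=\Lambda\psi/(4n)$ on the edge. It follows that, on each torus,
\begin{equation}\label{Phir}
\|\partial_r\Phi\|_{C^{10}(\T^2)}\le Cn^{-2}\mathfrak m(U)+o(1).
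\end{equation}
Up to terms in $\mathcal S^1$, this step changes $\partial_r\psi$ by $2\partial_r\Phi$. By the equation for $\Phi$, it changes $\frac{a'}a\psi$ by $-\partial_r\Phi$. It changes $\partial_rX$ by $DX\,P_1(\partial_r\Phi,0,0)$, with all coefficients evaluated on the edge. This last operator involves only tangential derivatives of $X|_{\partial M}$, and it loses at most five derivatives. Therefore \eqref{Phir} gives \eqref{size} for $U_0$.

\smallskip\noindent\textbf{Step 3: the exact solution.}
Apply Proposition \ref{newton} with $L_0=1/\delta$ and $P=n-2$. The additional correction is $o(1)$ in $C^{j_n}$, so \eqref{size} and \eqref{close} are preserved.
\end{proof}

Starting from \eqref{first}, for which $\|U\|_*+\mathfrak m(U)\le C\zeta$, we apply Proposition \ref{layer} for $n=300,301,\dots$. We choose $\delta_n\le2^{-n}\zeta$ so that all the $o(1)$ terms at step $n$ are at most $2^{-n}\zeta^2$. Since $\sum n^{-2}<\infty$, the bound $\|U\|_*+\mathfrak m(U)\le C\zeta$ holds at every stage, and the induction continues indefinitely.

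By \eqref{close}, the maps $X$, the functions $\psi$ and the multipliers converge, uniformly on $\mathcal P$. The limit solves \eqref{proj} in $\{r<1\}$ for the profile
\[a=\sqrt{A_s}\prod_{n\ge300}\tau(\rho/\delta_n).\]
It is continuous in $(q,s)$, the restriction $X|_{\partial M}$ is smooth, and
\begin{equation}\label{limit}
\begin{gathered}
\|U\|_*\le C\zeta,\qquad |\nabla^jX|\le C_j\rho^{-j},\\
X=\Id+\zeta\xi^*+O(\zeta^{7/5}),\qquad \lambda=\zeta\lambda^*+O(\zeta^{7/5}).
\end{gathered}
\end{equation}
At a given $\rho$, at most $\log_2(1/\rho)$ factors of the product differ from $1$. Hence
\[|\nabla^ja|\le C_j\,a\,\big(\rho^{-1}\log(2/\rho)\big)^j,\]
while $a\le C_n\rho^n$ for every $n$. Thus all derivatives of $a$ vanish to infinite order at the edge.

The map $X$ is a bi-Lipschitz embedding, and the derivatives of $X$ and of its inverse grow at most like powers of $1/\rho$. Consequently $u=X_*b$ and the pressure in \eqref{forced}, extended by zero, are of class $C^\infty$. They satisfy \eqref{forced} everywhere.

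\section{Balancing conditions and adjustment of the parameters}\label{s7}
It remains to choose $(q,s)$ so that $\lambda=0$. We test \eqref{forced} against the field $\partial_{x_1}$. Since
\[\Lie_{\partial_{x_1}}G=2\mu h^2(1+\mu x_1)\,dx_3^2,\qquad \dv_G\partial_{x_1}=\frac\mu{1+\mu x_1},\]
we obtain the balance of forces
\begin{equation}\label{balance}
\mu\mathcal T=\lambda_1c_1+\lambda_2c_2,
\end{equation}
where
\[\mathcal T=\int\Big(h^2(1+\mu x_1)\,dx_3(u)^2+\frac p{1+\mu x_1}\Big)d\mathrm{vol}_G,\qquad c_i=\int d\varpi_i(u,\partial_{x_1})\,d\mathrm{vol}_G .\]
For the straight tube, $d\varpi_1(u,\partial_{x_1})=\iota a\chi_0\cos^2\theta$. Hence $c_1>0$ when $\zeta$ is small.

The straight tube also has $p'=\iota^2Ar$ and $p(1)=0$, so its $\mathcal T$ equals $4\pi^2h^3\mathcal T_0$. For our solution, we use \eqref{limit} and
\begin{equation}\label{Hprime}
H'=\tfrac12A'\gamma(T)+A\gamma'(T),
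\end{equation}
together with the fact that $A=A_s$ for $\rho\ge\zeta$. They show that $\mathcal T$ is continuous on $\mathcal P$ and that $\mathcal T=4\pi^2h^3\mathcal T_0+O(\zeta)$, with $\mathcal T_0$ computed for $A_s$.

By Proposition \ref{straight}(a), for small $\zeta$ the function $\mathcal T$ has opposite signs on the sides $q=q_0\pm q_1$ of $\mathcal P$. By \eqref{signs} and \eqref{limit}, $\lambda_2$ has opposite signs on the sides $s=\pm s_1$. The Poincar\'e--Miranda theorem gives a point of $\mathcal P$ where $\mathcal T=\lambda_2=0$. There $\lambda_1=0$ as well, by \eqref{balance}. Transporting $(u,p)$ by \eqref{Pi}, we obtain a solution of \eqref{euler} in $C_c^\infty(\R^3)$.

We now check its properties, with $\ve=\mu$. Statement (i) follows from the construction. By \eqref{Hprime}, \eqref{limit} and Proposition \ref{straight}(b),
\[H'=-\frac{h^2}2Ar\Big[\Lambda(1+q^2r^2)-4q^2+O(\zeta)\Lambda\Big]<0\qquad\text{for }0<r<1 .\]
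Hence the level sets of $H$ in the tube are the image $\mathcal G$ of the axis and the images of the tori $\{r=\text{const}\}$, on which $b$ is linear. Since $\xi^*=(\cos z,\sin z,0)$ on the axis, \eqref{limit} gives the description of $\mathcal G$ in (ii).

Finally, let a nonzero Killing field $Y$ commute with $u$ in a connected neighbourhood of $\mathcal G$. Its flow preserves $\nabla H=u\times\curl u$, so $Y\cdot\nabla H$ is constant there. This constant is zero, because $\nabla H=0$ on $\mathcal G$. Hence the flow of $Y$ preserves the closed curve $\mathcal G$, which must then be a circle. A circle invariant under the rotation by $2\pi/N$ is horizontal, whereas the height of $\mathcal G$ is $\ve\zeta\sin Nt+O(\ve\zeta^{4/3})$. This contradiction proves (iii) and completes the proof of Theorem \ref{main}.

\section{Appendix}
\begin{proof}[Proof of Proposition \ref{linear}]
The field $\xi^0=y\int_0^1tJ^1(ty,z)\,dt$ is even and has divergence $J^1$. Subtracting it replaces $F^1$ by a form of size $O_L(L^2)$. It therefore suffices to treat $J^1=0$ and $F^1=O_L(1)$, and to prove $V=O_L(L^8)$. Let $k_0$ be an absolute bound for the number of $Z$-derivatives lost in any one formula below, and set
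\[\vartheta=\frac1{2k_0(n+3)} .\]

\smallskip\noindent\textbf{Step 1: weak solution and tangential derivatives.}
The right-hand side of \eqref{LM} is
\[\int_MA\Big(F^1(\dot\eta)+\frac{r\Lambda}2\eta_rF^1(T)\Big).\]
It is bounded on $\mathcal V$, because $\int_MA\Lambda\le C$. Lemma \ref{coercive} and the Lax--Milgram theorem give a unique solution $\xi$.

We project \eqref{LM} onto finitely many modes and test with powers of $\Lie_{\partial_\theta}^2+\Lie_{\partial_z}^2$ applied to $\xi$. These operators preserve parity and divergence. The terms of $\B$ involving $\gamma'$ commute with the shifts. After \eqref{parts}, the other terms have the coefficients $g$, $\Lambda\omega_1$ and $\dot\omega_2$, which are $O_L(1)$, and they pair only quantities controlled by $E$. The same is true of their commutators with $Z$. Induction on the order, with interpolation for odd orders, gives
\begin{equation}\label{tanreg}
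E(Z^k\xi)^{1/2}\le C_kL^{\vartheta|k|}.
\end{equation}

Every smooth, odd, divergence-free field $Q$ with zero average and compact support in $\{r<1\}$ equals $[b,\eta]$ for a test field $\eta$. It is given by
\begin{equation}\label{invert}
y\cdot\eta=a^{-1}\Lie_T^{-1}(y\cdot Q),\qquad \eta=a^{-1}\Lie_T^{-1}\Big(Q+\frac{a'}r(y\cdot\eta)T\Big),
\end{equation}
and $\dv\eta=0$ follows from $b(\dv\eta)=\dv Q=0$. By \eqref{weak} and parity, $a(\Theta^\#-F^1)$ annihilates all compactly supported divergence-free fields. By de Rham's theorem it equals $d(a\hat\psi)$ for an odd $\hat\psi$. Thus $\D_UV=(F^1,0)$ in the sense of distributions.

\smallskip\noindent\textbf{Step 2: the core.}
Let $Q=[b,\xi]$, so that $\dv Q=0$ and $\langle Q\rangle=0$. Taking the exterior derivative in \eqref{aTheta}, we find
\[d\big(g_0(Q)\big)=-d\big((g-g_0)(Q)\big)^\#-\Lie_\xi d\alpha+d\big(aF^1-X^*\varpi_{\hat\lambda}\big)^\# .\]
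The form $d\alpha$ is the flux form of a field $j_\theta(r)\partial_\theta+j_z(r)\partial_z$. Hence $\Lie_\xi d\alpha$ contains only $\xi$ and $Z\xi$. By \eqref{invert}, it is a tangential operator applied to $Q$.

We now use the flat $L^2$ estimate for the divergence and the curl, with nested radial cutoffs, after differentiating by $\nabla^jZ^k$. The only term of top order on the right is multiplied by $g-g_0=O(\ve_0)$, and it is absorbed after decreasing $\ve_0$ once and for all. The term $\Lie_\xi d\alpha$ has one $\nabla$ fewer and at most $k_0$ more $Z$-derivatives, and $L^{\vartheta k_0}\le L$. Induction on $j$, and on $|k|$ for fixed $j$, starting from \eqref{tanreg}, gives
\[\|\nabla^jZ^kQ\|_{L^2(r\le0.7)}\le C_{jk}L^{j+\vartheta|k|}.\]
The computation is justified by mollification, and it also shows that $Q$ is smooth in all of $\{r<1\}$. We recover $\xi$ from \eqref{invert}, and $\hat\psi$ from $\Lie_T\hat\psi=(\Theta^\#-F^1)(T)$.

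\smallskip\noindent\textbf{Step 3: the edge.}
By \eqref{tanreg}, and by \eqref{tang} evaluated on $T$, the functions $\xi$ and $\Phi$ and all their $Z$-derivatives lie in $L^2$ with the weight $A\ge c\rho^{2n+2}$. In particular, no multiple of $A^{-1}$ can occur in $\Phi$. The third equation in \eqref{edge} is therefore integrated from the edge:
\begin{equation}\label{volterra}
\Phi=\mathcal A\Big[\frac{\rho\,\partial_\rho a}aP_2(\xi_r,F^1_\tg)+\frac\rho{2r}\big(F^1_r-P_3(\Phi,\xi_r,F^1_\tg)\big)\Big].
\end{equation}
Here $\mathcal A$ is the operator \eqref{hardy} for the present profile. The description of its kernel shows that it is bounded for the norm $\|\rho^p\cdot\|_{L^2}$ when $0\le p\le n$. It is also bounded on Sobolev spaces in $\rho$, each derivative falling on the kernel costing at most $L$.

Suppose that $\rho^p(\xi_r,\Phi)$ is controlled in $L^2$ together with its $Z$-derivatives, where $1\le p\le n+1$. The second equation in \eqref{edge}, Step 2 and Hardy's inequality then control $\rho^{p-1}\xi_r$. After this, \eqref{volterra} controls $\rho^{p-1}\Phi$. Each such step loses at most $2k_0$ tangential derivatives. After $n+1$ steps, the choice of $\vartheta$ gives the case $j=0$ of
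\begin{equation}\label{edgereg}
\|\partial_r^jZ^k\xi_r\|_{L^2}\le C_{jk}L^{1+j+\vartheta|k|},\qquad \|\partial_r^jZ^k\Phi\|_{L^2}\le C_{jk}L^{1+j+\vartheta(|k|+k_0)} .
\end{equation}

Assume \eqref{edgereg} up to order $j$. The second equation in \eqref{edge} gives the bound of order $j+1$ for $\xi_r$, since $2\vartheta k_0\le1$. In \eqref{volterra}, the term containing $P_2$ is then controlled to order $j+1$. The remaining term gains one radial derivative, because
\[\partial_\rho\mathcal A(\rho f)=f-\frac{\rho\,\partial_\rho A}A\int_0^1\frac{A(t\rho)}{A(\rho)}f(t\rho)\,dt .\]
Thus \eqref{edgereg} holds for every $j$.

The first equation in \eqref{edge} now controls $\xi_\tg$. Equation \eqref{rad} controls $\hat\varphi=\hat\psi/\rho$, since $a/(\rho a')=O_L(1)$ in this region. Combining these bounds with Step 2 and the Sobolev embedding, we obtain $V=O_L(L^8)$. Continuity in $U$, $q$ and $s$ follows from the uniqueness in \eqref{LM} and the uniform estimates.
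\end{proof}

\end{document}
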